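\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\AGL}{AGL}
\newcommand{\E}{\mathbb{E}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Expansion in permutation groups]{Expansion in permutation groups: from pairs of points to the whole group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Every connected Cayley graph of $\Alt(n)$ or $\Sym(n)$ is expected to have diameter $O(n^2)$, and hence, in bounded degree, spectral gap $\gg n^{-4}$. We prove this bound on the gap, up to a power of $\log n$, whenever some non-trivial generator moves at most $(1/3-\epsilon)n$ points. The exponent $4$ is optimal.

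The underlying result is a comparison in the spirit of Aldous' spectral gap conjecture. For any symmetric random walk on $\Sym(n)$ whose steps move at most $(1/3-\epsilon)n$ points, the action on pairs of points determines the spectral gap in all irreducible representations of dimension greater than one, up to a power of $\log n$. The same holds for arbitrary steps, provided that a fixed proportion of them move between $\epsilon n$ and $(1/3-\epsilon)n$ points. The classification of finite simple groups is not used.
\end{abstract}
\maketitle

\section{Introduction}

The diameter bounds for $\Alt(n)$ in \cite{HS14} and \cite{Hel18} both pass through the following theorem, which we quote in the form given in \cite{Hel18}.

\begin{thm}[Babai--Beals--Seress \cite{BBS04}]\label{thm:bbs}
Let $A=A^{-1}$ generate $G=\Alt(n)$ or $G=\Sym(n)$. If some $g\in A$, $g\neq e$, satisfies $|\supp(g)|\leq (1/3-\epsilon)n$, then
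\[\diam \Gamma(G,A)\ll_\epsilon n^8(\log n)^{O(1)}.\]
\end{thm}

Here $\Gamma(G,A)$ is the Cayley graph and $\supp(g)$ is the set of points moved by $g$. Bamberg et al.\ \cite{BGH14} obtained a polynomial bound for supports of size up to $0.63n$.

Babai's conjecture asks, in the case of $\Alt(n)$, for a polynomial bound with no condition on $A$. Helfgott and Seress \cite{HS14} gave a quasipolynomial one, and Helfgott \cite{Hel18} derived nearly the same bound from a product theorem. A polynomial bound has since been proved by Buci\'c, He and Ku\v{c}er\'ak. (We know their theorem through its statement in \cite[Thm.~A.17]{Sep26}, and shall not use it.)

The true order of magnitude is thought to be $n^2$; see, e.g., \cite[\S 1]{EMST26}. The spectral gap of a Cayley graph is $\gg 1/(|A|\diam^2)$ \cite{DSC93}, so the corresponding prediction for the gap is $1/(|A|n^4)$. We shall confirm this prediction, up to logarithms, for all the generating sets in Theorem~\ref{thm:bbs}. We do so by estimating the gap directly, without going through the diameter.

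Let $\mu$ be a symmetric probability measure on $\Sym(n)$, $n\geq 5$. Each unitary representation $\pi$ gives a positive semidefinite operator
\[\mathcal{L}_\pi=1-\sum_g\mu(g)\pi(g).\]
Let $\gamma(\mu)$ be the least eigenvalue of $\mathcal{L}_\pi$ as $\pi$ ranges over the irreducible representations of dimension greater than $1$. If the support of $\mu$ generates $\Alt(n)$, this is the usual spectral gap of the random walk driven by $\mu$. If it generates $\Sym(n)$, the usual gap is the smaller of $\gamma(\mu)$ and twice the mass of the odd permutations.

Let $\gamma_2(\mu)$ be the spectral gap of the induced walk on ordered pairs of distinct points. Clearly $\gamma(\mu)\leq\gamma_2(\mu)$. Our first theorem is a converse.

\begin{thm}\label{thm:compare}
Let $0<\epsilon\leq 1/10$, and let $n$ be large enough in terms of $\epsilon$. Let $\mu$ be a symmetric probability measure on $\Sym(n)$.
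\begin{enumerate}
\item[(a)] If $|\supp(g)|\leq(1/3-\epsilon)n$ whenever $\mu(g)>0$, then
\[\gamma(\mu)\gg_\epsilon\frac{\gamma_2(\mu)}{(\log n)^{18}}.\]
\item[(b)] In general, if $\beta=\mu(\{g:\epsilon n\leq|\supp(g)|\leq(1/3-\epsilon)n\})$, then
\[\gamma(\mu)\gg_\epsilon\frac{\min(\beta,\gamma_2(\mu))}{(\log n)^{18}}.\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:gap}
Let $0<\epsilon\leq 1/10$. Let $A=A^{-1}$ generate $G=\Alt(n)$ or $G=\Sym(n)$. Assume that some product $g\neq e$ of at most $n$ elements of $A$ satisfies $|\supp(g)|\leq(1/3-\epsilon)n$. Then the spectral gap of $\Gamma(G,A)$ is
\[\gg_\epsilon\frac{1}{|A|\,n^4(\log n)^{18}}.\]
\end{thm}

The exponent $4$ cannot be lowered, even if $|A|=3$ and $A$ contains a transposition (\S\ref{subs:examples}). Since $g$ may be a product, the theorem also applies when $A$ contains a permutation that has a cycle of length $\ell\geq(2/3+\epsilon)n$ and whose order is not $\ell$.

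\begin{cor}
Under the assumptions of Theorem~\ref{thm:gap},
\[\diam\Gamma(G,A)\ll_\epsilon\sqrt{|A|}\,n^3(\log n)^{10}.\]
\end{cor}
\begin{proof}
A regular graph with $N$ vertices and spectral gap $\gamma$ has diameter $O(\gamma^{-1/2}\log N)$ \cite{AM85}.
\end{proof}

The model for Theorem~\ref{thm:compare} is Aldous' conjecture, proved by Caputo, Liggett and Richthammer \cite{CLR10}: for a measure on transpositions, the action on single points determines the gap exactly. Parzanchevski and Puder \cite{PP20} proved an asymptotic version for measures invariant under conjugation. We lose logarithms and need pairs, but we ask for no structure in $\mu$ beyond the sizes of supports.

For example, let $p$ be a prime. Take the maps $x\mapsto x\pm1$ and $x\mapsto-1/x$ on the projective line over $\mathbb{Z}/p\mathbb{Z}$, and add \emph{any} permutation moving about a quarter of the points, together with its inverse. Selberg's theorem \cite{Sel65} gives $\gamma_2\gg1$, and so the Cayley graph has gap $\gg(\log p)^{-18}$. Gaps of this quality or better were known for particular generators, such as Kassabov's expanders \cite{Kas07} and the gates of random reversible circuits \cite{CHH24}.

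Both theorems follow from one inequality. Call a random permutation $\sigma$ of $\Omega=\{1,\dotsc,n\}$ \emph{mixing} if, for all $x\neq y$ and $x'\neq y'$ in $\Omega$,
\begin{equation}\label{eq:mixing}
\frac{1-1/n}{n(n-1)}\leq\Prob(x^\sigma=x',\ y^\sigma=y')\leq\frac{1+1/n}{n(n-1)}.
\end{equation}
Note that the left side equals $1/n^2$.

\begin{thm}\label{thm:core}
Let $0<\epsilon\leq1/10$, and let $n$ be large enough in terms of $\epsilon$. Let $v$ be a vector in a unitary representation $\pi$ of $\Sym(n)$, and write $d(g)=\|\pi(g)v-v\|$. Let $\eta\geq 0$. Assume that
\begin{enumerate}
\item[(i)] there is a mixing random permutation $\sigma$ with $\E\,d(\sigma)^2\leq\eta^2$;
\item[(ii)] there is an $h\in\Sym(n)$ with $\epsilon n\leq|\supp(h)|\leq(1/3-\epsilon)n$ and $d(h)\leq\eta$.
\end{enumerate}
Let $v_0$ be the projection of $v$ to the space of $\Alt(n)$-invariant vectors. Then
\[\|v-v_0\|^2\ll_\epsilon(\log n)^{17}\eta^2.\]
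\end{thm}

The case $\eta=0$ amounts to a form of Bochert's theorem \cite{Boc92} on the minimal degree of $2$-transitive groups.

{\em Overall idea.} The usual way to exploit an element of small support is to take commutators until one reaches a $3$-cycle, and then to compare the given walk with the walk driven by all $3$-cycles, as in \cite{DSC93} and \cite{HSZ15}. The latter walk has gap of order $1/n$, and so a factor of $n$ is lost.

We shall instead match the size of the support to the representation. Suppose that a representation first occurs in the action on $k$-tuples. We test it against a random conjugate of an element whose support has size a small multiple of $n/k$. Such a conjugate moves an entry of a given $k$-tuple with constant probability, and it moves two entries much less often. Both facts, and the distribution of the destination of the entry that moves, are statements about \emph{pairs} of points. Thus (\ref{eq:mixing}) suffices to control the action on $k$-tuples, however large $k$ may be (Prop.~\ref{prop:one}).

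It remains to produce elements of every support size at polylogarithmic cost. The commutator and moment arguments we use for this go back to Bochert, and were applied to short words in \cite{BBS04}. What we add is control of the support from below as well as from above. The idea of treating small and large $k$ separately appears in \cite{Kas07}.

{\em Further perspectives.} We fall short of the full expected picture in two ways: we do not remove the assumption on supports from Theorem~\ref{thm:gap}, and our diameter bound has exponent $3$ rather than $2$. Some assumption on supports is needed in Theorem~\ref{thm:compare}; in part (b), $1/3-\epsilon$ cannot be replaced by $1/2$ (\S\ref{subs:examples}). It would be interesting to know whether the action on $t$-tuples, for some fixed $t$, controls the gap with no such assumption. Our method says nothing about classical groups of unbounded rank, for which see \cite{JM26}.

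{\em Notation.} Permutations act on the right. We put $z^\sigma=\sigma^{-1}z\sigma$ and $[y,z]=y^{-1}z^{-1}yz$, so that $\supp(z^\sigma)=\supp(z)^\sigma$. The set of $k$-tuples of distinct points of $\Omega$ is $\Omega^{(k)}$, and $\Sym(n)$ acts on $\ell^2(\Omega^{(k)})$ by $(\pi(g)f)(\mathbf{x})=f(\mathbf{x}^g)$. Constants implied by $\ll$, $\gg$ and $O(\cdot)$ are absolute, except for the dependence shown by a subscript.

\section{Toolbox}

\subsection{Displacement}

Let $v$ and $d$ be as in Theorem~\ref{thm:core}. Since $\pi$ is unitary, $d(g^{-1})=d(g)$ and $d(gg')\leq d(g)+d(g')$. In particular,
\begin{equation}\label{eq:triangle}
d(z^\sigma)\leq d(z)+2d(\sigma),\qquad d([y,z])\leq2d(y)+2d(z).
\end{equation}
Under assumption (i), Markov's inequality gives
\begin{equation}\label{eq:markov}
\Prob(d(\sigma)>10\eta)\leq1/100.
\end{equation}

\subsection{Graphs and random walks}

The \emph{lazy walk} driven by $\mu$ is $X_t=g_1g_2\dotsb g_t$, where the $g_i$ are independent with law $(\delta_e+\mu)/2$. The next two lemmas are standard.

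\begin{lem}\label{lem:walk}
Let $\mu$ be symmetric, with $\gamma_2=\gamma_2(\mu)>0$. Then $X_T$ is mixing for $T=\lceil6(\log n)/\gamma_2\rceil$. If $v$ is a unit eigenvector of $\mathcal{L}_\pi$ with eigenvalue $\gamma$, then
\[\sum_g\mu(g)d(g)^2=2\gamma,\qquad \E\,d(X_t)^2\leq t\gamma\quad\text{for all $t\geq 0$.}\]
\end{lem}
\begin{proof}
On functions of mean zero on $\Omega^{(2)}$, the operator of the lazy walk is symmetric, with eigenvalues in $[0,1-\gamma_2/2]$. Hence every entry of the $T$-step transition matrix is within $e^{-T\gamma_2/2}\leq n^{-3}$ of $1/(n(n-1))$. This gives (\ref{eq:mixing}).

Since $d(g)^2=2-2\operatorname{Re}\langle\pi(g)v,v\rangle$, the $\mu$-average of $d(g)^2$ is $2\gamma$, and $\E\,d(X_t)^2=2-2(1-\gamma/2)^t\leq t\gamma$.
\end{proof}

\begin{lem}\label{lem:pairgap}
Let $A=A^{-1}$ generate a $2$-transitive subgroup of $\Sym(n)$, and let $\mu$ be uniform on $A$. Then $\gamma_2(\mu)\geq1/(|A|n^4)$.
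\end{lem}
\begin{proof}
Let $N=n(n-1)$, and let $f:\Omega^{(2)}\to\mathbb{R}$ have mean $0$ and norm $1$. Two values of $f$ differ by at least $N^{-1/2}$. Join the corresponding vertices of the Schreier graph by a simple path. By Cauchy--Schwarz, the squares of the increments of $f$ along the path add up to at least $N^{-2}$. Each edge of the path is counted twice in
\[\langle\mathcal{L}_\pi f,f\rangle=\frac{1}{2|A|}\sum_{a\in A}\sum_{\mathbf{x}}(f(\mathbf{x}^a)-f(\mathbf{x}))^2,\]
and so this quantity is at least $1/(|A|N^2)$.
\end{proof}

We shall need two moments of the size of a random intersection.

\begin{lem}\label{lem:moments}
Let $\sigma$ be mixing, and let $\Delta,\Sigma\subset\Omega$. For distinct $x,y\in\Omega$,
\begin{equation}\label{eq:two}
\Prob(x,y\in\Delta^\sigma)\leq\left(1+\frac1n\right)\frac{|\Delta|^2}{n^2}.
\end{equation}
Moreover, for $I=|\Sigma\cap\Delta^\sigma|$ and $m=|\Sigma||\Delta|/n$,
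\[|\E I-m|\leq m/n,\qquad\E\,I(I-1)\leq(1+1/n)m^2.\]
\end{lem}
\begin{proof}
Sum (\ref{eq:mixing}) over the $|\Delta|(|\Delta|-1)$ possible preimages of $(x,y)$ to get (\ref{eq:two}). Summing (\ref{eq:two}) over pairs in $\Sigma$ gives the last inequality. Finally, (\ref{eq:mixing}) implies that $|\Prob(x^\sigma=x')-1/n|\leq1/n^2$ for all $x,x'$, whence the estimate for $\E I$.
\end{proof}

\subsection{Supports}

The following lemma is classical.

\begin{lem}\label{lem:comm}
Let $y,z\in\Sym(n)$ and $J=\supp(y)\cap\supp(z)$. Then
\[|\{x\in J:x^y\notin\supp(z)\}|\leq|\supp([y,z])|\leq3|J|.\]
In particular, $[y,z]$ is a $3$-cycle if $|J|=1$.
\end{lem}
\begin{proof}
The middle term counts the points $x$ with $x^{yz}\neq x^{zy}$. If $x\in J$ and $x^y\notin\supp(z)$, then $x^{yz}=x^y\neq x^{zy}$. This proves the lower bound.

Now suppose that none of $x$, $x^y$, $x^z$ lies in $J$. If $x\in\supp(y)$, then $z$ fixes both $x$ and $x^y$, and so $x^{yz}=x^{zy}$. The case $x\in\supp(z)$ is symmetric, and the remaining case is trivial. This proves the upper bound.

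If $|J|=1$, the two bounds show that the even permutation $[y,z]$ is non-trivial and moves at most three points.
\end{proof}

To enlarge a very small support, we use random subproducts, as in \cite{BLS97}.

\begin{lem}\label{lem:subproduct}
Let $0<\epsilon\leq1/2$. Let $y_1,\dotsc,y_r\in\Sym(n)$ have supports of size less than $\epsilon n$ whose union is $\Omega$. Then some product $y_{i_1}\dotsb y_{i_j}$, $i_1<\dotsb<i_j$, has support of size between $\epsilon n$ and $2\epsilon n$.
\end{lem}
\begin{proof}
Choose $e_1,\dotsc,e_r\in\{0,1\}$ uniformly and independently, and let $y=y_1^{e_1}\dotsb y_r^{e_r}$. Given $x\in\Omega$, let $i$ be the last index such that $y_i$ moves $x$. Then $y$ fixes $x$ if and only if $y_1^{e_1}\dotsb y_i^{e_i}$ does. Whatever $e_1,\dotsc,e_{i-1}$ may be, this happens for at most one value of $e_i$. Hence some $y$ moves at least $n/2$ points. Take its shortest initial segment that moves at least $\epsilon n$ points.
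\end{proof}

\subsection{Tools from representation theory}

Let $V_\lambda$ be the irreducible representation of $\Sym(n)$ attached to a partition $\lambda$ of $n$, and let $\lambda'$ be the conjugate partition. We use three standard facts. For the first two, see \cite{JK81}; the third is due to Frobenius (see \cite{Ing50}).
\begin{enumerate}
\item[(R1)] $V_{\lambda'}$ is the tensor product of $V_\lambda$ and the sign character.
\item[(R2)] For $0\leq k<n$, $V_\lambda$ occurs in $\ell^2(\Omega^{(k)})$ if and only if $\lambda_1\geq n-k$.
\item[(R3)] The sum of all $3$-cycles acts on $V_\lambda$ as the scalar $\sum_{(i,j)\in\lambda}(j-i)^2-\binom n2$.
\end{enumerate}
Define the \emph{level} of $V_\lambda$ to be $n-\max(\lambda_1,\lambda_1')$. The representations of level $0$ are the trivial one and the sign.

\begin{lem}\label{lem:frob}
Let $u$ lie in an irreducible representation $\pi$ of level $k$, and let $c$ be a uniformly random $3$-cycle. Then
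\[\E\,\|\pi(c)u-u\|^2\geq2(k/n)^3\|u\|^2.\]
\end{lem}
\begin{proof}
Number the boxes of $\lambda$ from $0$ to $n-1$, row by row. If $(i,j)$ has number $r$, then $|j-i|\leq\min(r,n-k-1)$. For the trivial representation, $|j-i|=r$. Hence the scalar in (R3) is smaller than the number of $3$-cycles by at least
\[\sum_{r=n-k}^{n-1}\left(r^2-(n-k-1)^2\right)\geq\sum_{l=1}^kl^2\geq\frac{k^3}{3}.\]
There are fewer than $n^3/3$ three-cycles. Thus $\E\,\pi(c)$ is a scalar no larger than $1-(k/n)^3$.
\end{proof}

\section{Finding elements of prescribed support}\label{sec:support}

In this section and the next, we work under the assumptions of Theorem~\ref{thm:core}. We have two operations at our disposal. The first roughly squares the density of a support.

\begin{lem}\label{lem:square}
Let $0<\theta\leq1/10$. Let $z$ have support of size $t\leq n/3$, and assume that $m=t^2/n$ is at least $10/\theta^2$. Then there is an even permutation $z_1$ with
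\[\frac m4\leq|\supp(z_1)|\leq3(1+\theta)m,\qquad d(z_1)\leq4d(z)+40\eta.\]
\end{lem}
\begin{proof}
Let $\Delta=\supp(z)$ and $I=|\Delta\cap\Delta^\sigma|$. By Lemma~\ref{lem:moments} and $m\leq n/9$,
\[\E(I-m)^2\leq\frac{3m^2}{n}+\left(1+\frac1n\right)m\leq2m.\]
Hence $\Prob(|I-m|>\theta m)\leq2/(\theta^2m)\leq1/5$.

Let $B$ be the number of $x\in\Delta$ such that both $x$ and $x^z$ lie in $\Delta^\sigma$. By (\ref{eq:two}), $\E B\leq(1+1/n)m/3\leq0.36m$, and so $\Prob(B>0.6m)\leq3/5$.

Together with (\ref{eq:markov}), these bounds show that some value of $\sigma$ satisfies
\[|I-m|\leq\theta m,\qquad B\leq0.6m,\qquad d(\sigma)\leq10\eta.\]
Let $z_1=[z,z^\sigma]$. By Lemma~\ref{lem:comm}, the size of its support lies between $I-B\geq0.3m$ and $3I$. The bound on $d(z_1)$ follows from (\ref{eq:triangle}).
\end{proof}

If we simply iterated Lemma~\ref{lem:square}, the uncertainty in the size of the support would itself be squared at each step. The second operation lets us correct the size as we go.

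\begin{lem}\label{lem:tune}
Let $z\neq e$ be even, with support of size $t$, and let $t\leq s\leq n/8$. Then there is an even permutation $z_1$ with
\[\frac s2<|\supp(z_1)|\leq s,\qquad d(z_1)\leq\frac st\,(d(z)+20\eta).\]
\end{lem}
\begin{proof}
If $t>s/2$, take $z_1=z$. Assume $t\leq s/2$, and let $y$ have support of size $u\leq s/2\leq n/16$. By Lemma~\ref{lem:moments}, the expected size of $\supp(y)\cap\supp(z^\sigma)$ is at most $t/8$. So, for some $\sigma$ with $d(\sigma)\leq10\eta$, this intersection has at most $t/4$ points. The support of $yz^\sigma$ contains the symmetric difference of the two supports, and therefore
\[u+t/2\leq|\supp(yz^\sigma)|\leq u+t.\]

Start from $y=z$, and repeat this step until the support has more than $s/2$ points. It then has at most $s/2+t\leq s$ points. If the final product has $j$ factors, then the previous one moved at least $jt/2$ and at most $s/2$ points. Hence $j\leq s/t$.
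\end{proof}

\begin{prop}\label{prop:sizes}
For every real $s$ with $16000\leq s\leq n/8$, there is an even permutation $z$ with
\[s/2<|\supp(z)|\leq s,\qquad d(z)\ll_\epsilon(\log n)^8\eta.\]
\end{prop}
\begin{proof}
Let $D(s)$ be the least value of $d(z)$ for $z$ even with $s/2<|\supp(z)|\leq s$.

We first treat $n/100\leq s\leq n/8$. Apply Lemma~\ref{lem:square} with $\theta=\epsilon$ to $h$, then to the resulting element, and so on. At each step, a support of size $t\leq(1/3-\epsilon)n$ is replaced by one of size at least $t^2/(4n)$ and at most
\[3(1+\epsilon)(1/3-\epsilon)t\leq(1-2\epsilon)t.\]
For $O_\epsilon(1)$ steps, the supports remain of size $\gg_\epsilon n$, so the lemma does apply when $n$ is large. We thus reach an even $z$ with $n\ll_\epsilon|\supp(z)|\leq n/100$ and $d(z)\ll_\epsilon\eta$. By Lemma~\ref{lem:tune},
\begin{equation}\label{eq:base}
D(s)\ll_\epsilon\eta\qquad\text{for $n/100\leq s\leq n/8$.}
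\end{equation}

Now let $16000\leq s<n/100$. Put $s'=\sqrt{sn}/2$, so that $5s<s'<n/20$. Take $z$ attaining $D(s')$, with support of size $t$. Then $m=t^2/n$ satisfies
\[1000\leq s/16<m\leq s/4.\]
Lemma~\ref{lem:square}, with $\theta=1/10$, gives an even element whose support has size between $s/64$ and $s$. Applying Lemma~\ref{lem:tune} to it, we obtain $D(s)\leq64(4D(s')+60\eta)$, and so
\[D(s)+16\eta\leq2^8\,(D(s')+16\eta).\]

Let $L(s)=\log(n/(4s))$. Then $L(s)=2L(s')$. Hence the ratio $(D(s)+16\eta)/L(s)^8$ does not decrease when $s$ is replaced by $s'$. After finitely many replacements we arrive in the range of (\ref{eq:base}), where $L\geq\log2$. Therefore $D(s)\ll_\epsilon L(s)^8\eta$.
\end{proof}

At the bottom of the range, we obtain $3$-cycles.

\begin{prop}\label{prop:three}
Let $c$ be a uniformly random $3$-cycle. Then
\[\E\,d(c)^2\ll_\epsilon(\log n)^{16}\eta^2.\]
\end{prop}
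\begin{proof}
Let $z$ be given by Prop.~\ref{prop:sizes} with $s=16000$. Put $\Delta=\supp(z)$ and $m=|\Delta|^2/n$. Let $\tau$ be an independent copy of $\sigma$, and let $I=|\Delta^\sigma\cap\Delta^\tau|$. The indicator of the event $I=1$ lies between $I-I(I-1)$ and $I$. By Lemma~\ref{lem:moments}, for $n$ large, the probability of this event given any value of $\sigma$, or given any value of $\tau$, is between $m/2$ and $2m$. By (\ref{eq:markov}),
\[\Prob\left(I=1,\ d(\sigma)\leq10\eta,\ d(\tau)\leq10\eta\right)\geq\frac m2-2\cdot\frac{2m}{100}>0.\]
For such $\sigma$ and $\tau$, the commutator $c_0=[z^\sigma,z^\tau]$ is a $3$-cycle, and $d(c_0)\ll_\epsilon(\log n)^8\eta$.

Fix distinct points $a,b\in\supp(c_0)$. For $x\neq y$, let $\sigma_{xy}$ minimize $d$ among the permutations taking $(a,b)$ to $(x,y)$. By (\ref{eq:mixing}),
\[\frac1{n^2}\sum_{x\neq y}d(\sigma_{xy})^2\leq\E\,d(\sigma)^2\leq\eta^2.\]
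Hence the $3$-cycles $c_{xy}=c_0^{\sigma_{xy}}$ satisfy $d(c_{xy})^2\ll_\epsilon(\log n)^{16}\eta^2$ on average over $(x,y)$.

Let $x,y,w$ be distinct. The supports of $c_{xy}$ and $c_{xw}$ intersect, so these two $3$-cycles generate the alternating group on the union of their supports. That group has order at most $60$ and contains $(x\,y\,w)$. Thus
\[d((x\,y\,w))\leq60\,(d(c_{xy})+d(c_{xw})).\]
Square, and average over $x$, $y$ and $w$.
\end{proof}

\section{Main argument}

\subsection{Moving one point at a time}

The next proposition is the step that takes us from pairs to $k$-tuples.

\begin{prop}\label{prop:one}
Let $\sigma$ be mixing. Let $z\neq e$ be even, with support of size $t$. Let $\pi$ be an irreducible representation of level $k\geq1$, where $kt\leq n/16$. Then every vector $f$ of $\pi$ satisfies
\[\E\,\|\pi(z^\sigma)f-f\|^2\geq\frac{kt}{n}\|f\|^2.\]
\end{prop}
\begin{proof}
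Write $g=z^\sigma$. Since $g$ is even, (R1) allows us to assume that $\pi=V_\lambda$ with $\lambda_1=n-k$. By (R2), we can regard $f$ as a function on $\Omega^{(k)}$. Summation over any one coordinate is an equivariant map to $\ell^2(\Omega^{(k-1)})$, and so, again by (R2), it annihilates $f$.

Write $\mathbf{x}\sim\mathbf{y}$ if $\mathbf{x},\mathbf{y}\in\Omega^{(k)}$ differ in exactly one coordinate. Each $\mathbf{x}$ has $k(n-k)$ neighbours, and, by what we have just said, $\sum_{\mathbf{y}\sim\mathbf{x}}f(\mathbf{y})=-kf(\mathbf{x})$. Summing over ordered pairs, we get
\begin{equation}\label{eq:dirichlet}
\sum_{\mathbf{x}\sim\mathbf{y}}|f(\mathbf{x})-f(\mathbf{y})|^2=2k(n-k+1)\|f\|^2.
\end{equation}

Let $\mathbf{x}\sim\mathbf{y}$ differ in the $i$th coordinate. We have $x_i^g=y_i$ exactly when $\sigma$ takes $(a,a^z)$ to $(x_i,y_i)$ for some $a\in\supp(z)$. These $t$ events are disjoint, so (\ref{eq:mixing}) gives $\Prob(x_i^g=y_i)\geq t/n^2$. Therefore
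\begin{equation}\label{eq:kernel}
\Prob(\mathbf{x}^g=\mathbf{y})\geq\frac{t}{n^2}-R(\mathbf{x},\mathbf{y}),
\end{equation}
where
\[R(\mathbf{x},\mathbf{y})=\Prob\left(x_i^g=y_i\text{ and }x_j\in\supp(g)\text{ for some }j\neq i\right).\]

We have no useful bound on an individual $R(\mathbf{x},\mathbf{y})$, since it involves three points. However, we can bound row and column sums. Fix $\mathbf{x}$ and $i$. As $y_i$ varies, the events defining $R(\mathbf{x},\mathbf{y})$ are disjoint, and each of them implies that $x_i$ and some other $x_j$ lie in $\supp(g)$. By (\ref{eq:two}),
\[\sum_{\mathbf{y}:\,\mathbf{y}\sim\mathbf{x}}R(\mathbf{x},\mathbf{y})\leq\sum_{i\neq j}\Prob(x_i,x_j\in\supp(g))\leq2\left(\frac{kt}{n}\right)^2.\]
If instead we fix $\mathbf{y}$ and $i$, and let $x_i$ vary, the events are again disjoint, and each implies that $y_i$ and some other $y_j$ lie in $\supp(g)$. The sum over $\mathbf{x}$ thus obeys the same bound. Since $|f(\mathbf{x})-f(\mathbf{y})|^2\leq2|f(\mathbf{x})|^2+2|f(\mathbf{y})|^2$, it follows that
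\begin{equation}\label{eq:error}
\sum_{\mathbf{x}\sim\mathbf{y}}R(\mathbf{x},\mathbf{y})|f(\mathbf{x})-f(\mathbf{y})|^2\leq8\left(\frac{kt}{n}\right)^2\|f\|^2.
\end{equation}

Now
\[\E\,\|\pi(g)f-f\|^2=\sum_{\mathbf{x},\mathbf{y}}\Prob(\mathbf{x}^g=\mathbf{y})\,|f(\mathbf{x})-f(\mathbf{y})|^2.\]
Keep only the terms with $\mathbf{x}\sim\mathbf{y}$, and apply (\ref{eq:dirichlet})--(\ref{eq:error}). The result is at least
\[\frac{kt}{n}\left(\frac{2(n-k+1)}{n}-\frac{8kt}{n}\right)\|f\|^2.\]
As $t\geq2$, we have $k\leq n/32$. The expression in parentheses is therefore at least $31/16-1/2>1$.
\end{proof}

We can now prove Theorem~\ref{thm:core}. Write $v=\sum_{k\geq0}v_k$, where $v_k$ lies in the sum of the irreducible constituents of level $k$. This agrees with the definition of $v_0$ in the theorem. The decomposition is orthogonal and invariant, so that
\[d(g)^2=\sum_k\|\pi(g)v_k-v_k\|^2\qquad\text{for every $g$.}\]

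\subsection{The case of low level}

Let $K\leq10^{-6}n$ be a power of $2$, possibly $K=1$. Let $z$ be given by Prop.~\ref{prop:sizes} with $s=n/(32K)$, and let $t=|\supp(z)|$. For $K\leq k<2K$, we have $1/64\leq kt/n\leq1/16$. By Prop.~\ref{prop:one} and (\ref{eq:triangle}),
\[\frac1{64}\sum_{K\leq k<2K}\|v_k\|^2\leq\E\,d(z^\sigma)^2\leq2d(z)^2+8\eta^2\ll_\epsilon(\log n)^{16}\eta^2.\]
There are $O(\log n)$ values of $K$. Hence
\[\sum_{1\leq k\leq10^{-6}n}\|v_k\|^2\ll_\epsilon(\log n)^{17}\eta^2.\]

\subsection{The case of high level}

Let $c$ be a uniformly random $3$-cycle. By Lemma~\ref{lem:frob} and Prop.~\ref{prop:three},
\[\sum_{k>10^{-6}n}\|v_k\|^2\ll\E\,d(c)^2\ll_\epsilon(\log n)^{16}\eta^2.\]
Adding the two estimates, we obtain Theorem~\ref{thm:core}. \qed

\section{Spectral gaps}

Let $\mu$ be a symmetric probability measure, and write $\gamma=\gamma(\mu)$, $\gamma_2=\gamma_2(\mu)$. We may assume that $\gamma_2>0$. Choose a unit eigenvector $v$ of $\mathcal{L}_\pi$ with eigenvalue $\gamma$, where $\pi$ is irreducible of dimension greater than $1$. Then $v_0=0$. By Lemma~\ref{lem:walk}, $\sigma=X_T$ is mixing and $\E\,d(\sigma)^2\leq T\gamma$, where $T\ll(\log n)/\gamma_2$. Theorem~\ref{thm:core} now tells us that
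\begin{equation}\label{eq:final}
1\ll_\epsilon(\log n)^{17}\left(\frac{\gamma\log n}{\gamma_2}+d(h)^2\right)
\end{equation}
for every $h$ with $\epsilon n\leq|\supp(h)|\leq(1/3-\epsilon)n$. Call such an $h$ \emph{admissible}. Since $\epsilon\leq1/10$, any support of size between $\epsilon n$ and $2\epsilon n$ will do. Our task is to find an admissible $h$ with $d(h)$ small.

\subsection{Comparison with pairs}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
We start with (b), where we may assume that $\beta>0$. Since $\sum_g\mu(g)d(g)^2=2\gamma$, some admissible $h$ has $d(h)^2\leq2\gamma/\beta$. The conclusion follows from (\ref{eq:final}).

For (a), let $\rho$ be the first time $t$ at which $|\supp(X_t)|\geq\epsilon n$. The expected number of fixed points of $X_T$ is at most $2$, so $\rho\leq T$ with probability at least $1/2$. Consider the three random variables
\[d(X_T)^2,\qquad\sum_{t=1}^Td(g_t)^2,\qquad 1_{\rho\leq T}\cdot d(X_\rho^{-1}X_T)^2.\]
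By Lemma~\ref{lem:walk}, each has expectation at most $T\gamma$. (For the third, note that, given $\rho=t\leq T$, the product $X_\rho^{-1}X_T=g_{t+1}\dotsb g_T$ has the law of $X_{T-t}$.) Hence there is an outcome in which $\rho\leq T$ and all three are at most $100T\gamma$. In that outcome,
\[d(g_\rho)^2\leq100T\gamma,\qquad d(X_\rho)^2\leq400T\gamma.\]

If $g_\rho$ moves at least $\epsilon n$ points, it is admissible, by the assumption on $\mu$. Otherwise $X_\rho=X_{\rho-1}g_\rho$ moves between $\epsilon n$ and $2\epsilon n$ points, and so $X_\rho$ is admissible. In either case, (\ref{eq:final}) gives $1\ll_\epsilon(\log n)^{18}\gamma/\gamma_2$.
\end{proof}

\subsection{The worst case}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We can assume that $n$ is large in terms of $\epsilon$, since only finitely many connected graphs are left out. Let $\mu$ be uniform on $A$. By Lemma~\ref{lem:pairgap}, $1/\gamma_2\leq|A|n^4$. By Lemma~\ref{lem:walk}, $d(a)^2\leq2|A|\gamma$ for every $a\in A$.

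We claim that some admissible $h$ is a product of at most $3n^2$ elements of $A$. If $|\supp(g)|\geq\epsilon n$, take $h=g$. Otherwise, for each $x\in\Omega$, conjugate $g$ by a word of length less than $n$ so as to obtain an element $y_x$ that moves $x$; this is possible by transitivity. Each $y_x$ has length at most $3n$, and Lemma~\ref{lem:subproduct} gives the claim.

Thus $d(h)^2\leq18n^4|A|\gamma$, and (\ref{eq:final}) yields
\[\gamma\gg_\epsilon\frac{1}{|A|n^4(\log n)^{18}}.\]
If $G=\Sym(n)$, we must also consider the sign character. Its eigenvalue is at least $2/|A|$, since $A$ contains an odd permutation.
\end{proof}

\subsection{Two examples}\label{subs:examples}

Let us first show that the exponent $4$ in Theorem~\ref{thm:gap} is optimal. Let $n\geq5$ be odd, and identify $\Omega$ with $\mathbb{Z}/n\mathbb{Z}$. Let $A$ consist of the maps $x\mapsto x\pm2$ and the transposition $(0\;1)$. This set generates $\Sym(n)$.

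The points $0$ and $1$ cut the cycle $0,2,4,\dotsc$ into two arcs, of lengths $(n+1)/2$ and $(n-1)/2$. Interpolating linearly along each arc, we get a function $\psi:\Omega\to[0,1]$ with
\[\psi(0)=0,\qquad\psi(1)=1,\qquad|\psi(x+2)-\psi(x)|\leq\frac2{n-1}.\]
Put $F(x)=e^{2\pi i(x-\psi(x))/n}$, and define $f(x,y)=F(x)\overline{F(y)}$ on $\Omega^{(2)}$. Since $F(0)=F(1)$, the transposition fixes $f$. The other two generators change each value of $f$ by $O(n^{-2})$. Moreover, $|f|=1$ everywhere, and $\sum_xF(x)=O(1)$, so the mean of $f$ is $O(1/n)$. Subtracting the mean, we conclude that
\[\gamma\leq\gamma_2\ll n^{-4}.\]

Next, let us see that the range of supports in Theorem~\ref{thm:compare}(b) must be restricted at both ends. Let $n=2^r$, $r\geq3$, and let $H=\AGL_r(\mathbb{F}_2)$ act on $\Omega=\mathbb{F}_2^r$. Let $\mu$ be the average of three measures: the uniform measure on $H$, the point mass at a transvection, and the uniform measure on the $3$-cycles. Permutations of support $n/2$ have mass at least $1/3$, and so do permutations of support $3$. Since $H$ is $2$-transitive, $\gamma_2(\mu)\geq1/3$.

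On the other hand, $H$ preserves the set of quadruples with sum zero, and so fixes a unit vector of mean zero in $\ell^2(\Omega^{(4)})$. A random $3$-cycle moves a given quadruple with probability at most $12/n$. Hence $\gamma(\mu)\ll1/n$.

\begin{thebibliography}{EMST26}

\bibitem[AM85]{AM85} N.~Alon and V.~D. Milman, \emph{$\lambda_1$, isoperimetric inequalities for graphs, and superconcentrators}, J. Combin. Theory Ser. B \textbf{38} (1985), 73--88.

\bibitem[BBS04]{BBS04} L.~Babai, R.~Beals and \'A.~Seress, \emph{On the diameter of the symmetric group: polynomial bounds}, Proc. 15th ACM--SIAM Symposium on Discrete Algorithms (2004), 1108--1112.

\bibitem[BGH+14]{BGH14} J.~Bamberg, N.~Gill, T.~Hayes, H.~A. Helfgott, \'A.~Seress and P.~Spiga, \emph{Bounds on the diameter of Cayley graphs of the symmetric group}, J. Algebraic Combin. \textbf{40} (2014), 1--22.

\bibitem[BLS97]{BLS97} L.~Babai, E.~M. Luks and \'A.~Seress, \emph{Fast management of permutation groups I}, SIAM J. Comput. \textbf{26} (1997), 1310--1342.

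\bibitem[Boc92]{Boc92} A.~Bochert, \emph{Ueber die Classe der transitiven Substitutionengruppen}, Math. Ann. \textbf{40} (1892), 176--193.

\bibitem[CHH+24]{CHH24} C.-F. Chen, J.~Haah, J.~Haferkamp, Y.~Liu, T.~Metger and X.~Tan, \emph{Incompressibility and spectral gaps of random circuits}, arXiv:2406.07478.

\bibitem[CLR10]{CLR10} P.~Caputo, T.~M. Liggett and T.~Richthammer, \emph{Proof of Aldous' spectral gap conjecture}, J. Amer. Math. Soc. \textbf{23} (2010), 831--851.

\bibitem[DSC93]{DSC93} P.~Diaconis and L.~Saloff-Coste, \emph{Comparison techniques for random walk on finite groups}, Ann. Probab. \textbf{21} (1993), 2131--2156.

\bibitem[EMST26]{EMST26} S.~Eberhard, E.~Maini, L.~Sabatini and G.~Tracey, \emph{Diameter bounds for arbitrary finite groups and applications}, arXiv:2604.15303.

\bibitem[Hel18]{Hel18} H.~A. Helfgott, \emph{Growth in linear algebraic groups and permutation groups: towards a unified perspective}, arXiv:1804.03049.

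\bibitem[HS14]{HS14} H.~A. Helfgott and \'A.~Seress, \emph{On the diameter of permutation groups}, Ann. of Math. (2) \textbf{179} (2014), 611--658.

\bibitem[HSZ15]{HSZ15} H.~A. Helfgott, \'A.~Seress and A.~Zuk, \emph{Random generators of the symmetric group: diameter, mixing time and spectral gap}, J. Algebra \textbf{421} (2015), 349--368.

\bibitem[Ing50]{Ing50} R.~E. Ingram, \emph{Some characters of the symmetric group}, Proc. Amer. Math. Soc. \textbf{1} (1950), 358--369.

\bibitem[JK81]{JK81} G.~James and A.~Kerber, \emph{The representation theory of the symmetric group}, Addison-Wesley, 1981.

\bibitem[JM26]{JM26} U.~Jezernik and M.~Mi\v{s}\v{c}i\v{c}, \emph{Diameter of $\mathrm{SL}_n(\mathbf{F}_q)$ with generating sets containing an element of bounded support}, arXiv:2612.39918.

\bibitem[Kas07]{Kas07} M.~Kassabov, \emph{Symmetric groups and expander graphs}, Invent. Math. \textbf{170} (2007), 327--354.

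\bibitem[PP20]{PP20} O.~Parzanchevski and D.~Puder, \emph{Aldous' spectral gap conjecture for normal sets}, Trans. Amer. Math. Soc. \textbf{373} (2020), 7067--7086.

\bibitem[Sel65]{Sel65} A.~Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. \textbf{8} (1965), 1--15.

\bibitem[Sep26]{Sep26} \emph{Superpolylogarithmic lower bound for the separating words problem}, arXiv:2612.21244.

\end{thebibliography}
\end{document}
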